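\documentclass[12pt]{amsart}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{booktabs}
\usepackage{natbib}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{example}{Example}
\newtheorem{remark}{Remark}
\newenvironment{definition}[1][Definition]{\medskip\noindent\textbf{#1.} }{\medskip}
\newcommand{\E}{\mathbb{E}}

\begin{document}
\title{Noise Thresholds for General Circuits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study Boolean circuits in which each gate has at most $k$ arguments and errs independently with probability $\varepsilon$. Evans and Schulman showed that reliable computation is impossible when $k(1-2\varepsilon)^2<1$. Sharper bounds are known for formulas, but their proofs do not allow the output of a gate to be reused. We show that the Evans--Schulman bound is not the noise threshold of circuits for any $k\geq2$, with no restriction on size, fan-out, or wiring. For a range of error rates strictly below that bound, a reliably computed function depends on only boundedly many variables. We also give numerical bounds in two classical cases. Reliable computation fails at $\varepsilon=0.14$ for two-input gates and at $\varepsilon=0.21$ for three-input majority gates.
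\end{abstract}

\maketitle

\section{Introduction}

Physical components make mistakes. A designer can answer this with redundancy, computing each intermediate result several times and putting the copies to a vote. The vote is itself taken by a faulty component, so redundancy helps only when mistakes are rare enough. \citet{vn} showed that it does help at some positive error rate: every Boolean function can then be computed with a probability of error bounded away from one half. The supremum of the error rates at which this can be done is called the \emph{noise threshold}.

Suppose that each gate has at most $k$ arguments and that its output is flipped with probability $\varepsilon$. The standard upper bound on the threshold comes from an accounting of information due to \citet{es99}. A gate gathers information from $k$ wires, and at most a fraction $(1-2\varepsilon)^2$ of it survives the noise. When $k(1-2\varepsilon)^2<1$, information is destroyed faster than it is gathered. To our knowledge, this has remained the best published bound for general circuits, for every $k$. We ask whether it is the true threshold.

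There is reason to think that it is not. The accounting charges nothing for compressing $k$ bits into one. In a formula, where each output is used once, the arguments of a gate are independent and the cost of compression can be computed. In a circuit they can be dependent in complicated ways. The subcircuit that produces one argument may even read the other arguments, noise included, and adapt to them. We cannot exclude this by arranging the circuit in layers, since a value copied from one layer to the next is corrupted again.

Our first result describes the structure of noisy circuits. For each $k\geq2$ there is a $\gamma>0$ such that, whenever $k(1-2\varepsilon)^2\leq1+\gamma$, the mean output of any circuit can be estimated from a random set of inputs of expected size at most two. The estimate is unbiased and its second moment is at most one. Our second result answers the question above. At these error rates, a function that is computed reliably depends on boundedly many variables. Hence the Evans--Schulman bound is not tight for any fan-in.

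The constant $\gamma$ in these results is explicit but extremely small. Our third result gives visible improvements for two classical sets of gates. It lowers the bound from $0.1464\ldots$ to $0.14$ for arbitrary two-input gates, and from $0.2113\ldots$ to $0.21$ for three-input majority gates. We do not determine the exact threshold.

After a discussion of earlier work, Section 2 sets out the model. Section 3 contains the results for general fan-in, and Section 4 contains the numerical bounds. Section 5 describes what remains open.

\subsection{Related Literature}

Upper bounds on the noise threshold begin with \citet{pip}, who showed that formulas fail when $k(1-2\varepsilon)<1$. \citet{feder} extended this to circuits, and \citet{es99} replaced $1-2\varepsilon$ by its square. Closest to our work are \citet{es99} and \citet{pw}. The latter recast the bound as a comparison with site percolation, in which each gate is open with probability $(1-2\varepsilon)^2$. The operation that we call opening is this comparison, written in terms of second moments. See \citet{mp} for the equivalence between comparisons of channels by mutual information and by $\chi^2$-divergence. We also use the familiar description of a noisy bit as a mixture of an exact copy and an independent fair coin; see, \emph{e.g.}, \citet{ekps}. Our contribution is a way to postpone and combine these two operations so that a strict gain arises in every circuit.

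A second literature finds exact thresholds for formulas. \citet{hw} obtain $1/6$ for $k=3$, and \citet{es03} treat all odd $k$. \citet{ep} obtain $(3-\sqrt7)/4\approx0.0886$ for NAND gates, and \citet{unger} extends this to all two-input gates. It has been conjectured that circuits have the same thresholds as formulas. \citet{swh} discuss conjectures of this kind and connect them to limits on nonlocal correlations.

Our results also bear on the transmission of a single bit through a network. \citet{mmp} study this problem on directed acyclic graphs and find sharp thresholds for majority processing on random graphs. \citet{jklm} show that message passing with bounded memory does not attain the Kesten--Stigum bound on trees. As here, the loss comes from quantization, but their setting has the independence of a tree.

\section{The Model}

\subsection{Circuits}

Bits take values in $\{-1,1\}$. We fix an integer $k\geq2$ and an error rate $\varepsilon\in[0,1/2]$, and we write
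\[
\theta=1-2\varepsilon,\qquad \eta=\theta^2 .
\]

\begin{definition}
A \emph{circuit} is a finite list of \emph{nodes}, consisting of \emph{inputs} $1,\dots,n$ followed by \emph{gates}. Each gate $v$ reads a set $P(v)$ of at most $k$ earlier nodes and has a function $g_v:\{-1,1\}^{P(v)}\to\{-1,1\}$. On input $x\in\{-1,1\}^n$, the nodes take the values
\[
Y_i=x_i,\qquad Y_v=\xi_v\,g_v(Y_{P(v)}),
\]
where the $\xi_v$ are independent signs with mean $\theta$.
\end{definition}

A node may be read by any number of later gates, and all of them see the same value. We write $\E_x$ for expectation over the noise on input $x$. Edges are directed from a node to the gates that read it.

\begin{definition}
A circuit \emph{computes} $f:\{-1,1\}^n\to\{-1,1\}$ with \emph{advantage} $\Delta>0$ if it has a node $o$ with $f(x)\E_xY_o\geq\Delta$ for all $x$. The \emph{noise threshold} $\varepsilon_k$ is the supremum of the error rates for which there is a $\Delta>0$ such that every Boolean function is computed by some circuit with advantage $\Delta$.
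\end{definition}

In this notation, the Evans--Schulman bound is $\varepsilon_k\leq\frac12-\frac1{2\sqrt k}$.

\subsection{Sampling}

We compare an observer of a set of nodes with a second observer, who sees a random set of inputs without noise.

\begin{definition}
Let $S$ be a set of nodes. A random set $T\subseteq\{1,\dots,n\}$ \emph{samples} $S$ if, for every $\varphi:\{-1,1\}^S\to\mathbb R$, there are functions $F_A:\{-1,1\}^A\to\mathbb R$, one for each $A\subseteq\{1,\dots,n\}$, such that for all $x$,
\[
\E F_T(x_T)=\E_x\varphi(Y_S)\quad\text{and}\quad \E F_T(x_T)^2\leq\E_x\varphi(Y_S)^2 .
\]
\end{definition}

The distribution of $T$ depends on neither $x$ nor $\varphi$. The estimates $F_A$ may lie far outside the range of $\varphi$. Thus the second observer need not be able to simulate the first.

\section{Sampling and the Noise Threshold}

Given a set $S$ of nodes, let $d(v)$ be the length of a shortest directed path from $v$ to $S$, with $d(v)=\infty$ if there is none.

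\begin{theorem}\label{thm:sample}
For every $k\geq2$ there is a $\gamma>0$ with the following property. If $k\eta\leq1+\gamma$, then every set $S$ of nodes in every circuit is sampled by a random set $T$ satisfying
\[
\E\sum_{i\in T}(1+\gamma)^{d(i)}\leq2|S| .
\]
\end{theorem}

Proofs are collected in the appendices. An input that is seldom in $T$ can have little effect on $S$, and this gives the next result.

\begin{theorem}\label{thm:threshold}
Let $\gamma$ be as in Theorem~\ref{thm:sample} and suppose that $k\eta\leq1+\gamma$.
\begin{enumerate}
\item A function that is computed with advantage $\Delta$ depends on at most $2/\Delta^2$ variables.
\item If $x$ and $x'$ differ only in coordinate $i$, then the total variation distance between the distributions of $Y_S$ on $x$ and on $x'$ is at most $\sqrt{2|S|}\,(1+\gamma)^{-d(i)/2}$.
\end{enumerate}
In particular, for every $k\geq 2$,
\[
\varepsilon_k\leq\frac12-\frac12\sqrt{\frac{1+\gamma}{k}}<\frac12-\frac1{2\sqrt k}.
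\]
\end{theorem}

One might try to prove this by showing that a gate with several informative arguments always discards some of their information. The following example shows that it need not.

\begin{example}\label{ex:lossless}
Let $g(z_1,z_2,z_3,z_4)$ equal $z_1$ if $z_1=z_2$, equal $z_3$ if $(z_1,z_2)=(1,-1)$, and equal $z_4$ if $(z_1,z_2)=(-1,1)$. Suppose that the arguments have distribution $(1+t\,g(z))/16$, where $t$ is an unknown parameter. At $t=0$, the first $j$ arguments have Fisher information
\[
\E\big[\E[g\mid z_1,\dots,z_j]^2\big]=j/4 .
\]
Each argument adds the same amount of information, and yet the single bit $g$ is a sufficient statistic for all four.
\end{example}

In Example~\ref{ex:lossless}, the third argument is informative only when the first two select it. Dependence of this kind is possible when the subcircuit behind $z_3$ reads $z_1$ and $z_2$. A proof for general circuits must therefore look beyond one gate at a time.

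The idea behind Theorem~\ref{thm:sample} is to explore the circuit backward from $S$. An observation of a noisy gate can be replaced, with probability $\eta$, by observations of its arguments, and otherwise by nothing. Doing this at once at every gate gives the Evans--Schulman bound. We instead let each observation grow into a tree of gates, and we wait for an opportunity to save. If two leaves land on the same node, that node has to be observed only once. If a tree reaches an input, or a gate with fewer than $k$ arguments, there is also a saving.

Otherwise the tree becomes large, and one argument of its root has a large subtree. If the root always depends on this argument, two noise variables multiply and the tree is cheap to replace. If not, some values of the other arguments make the subtree irrelevant. With positive probability the noise alone forces those values. Finding out whether it has done so costs a bounded number of observations, and we pay this cost only when the subtree would otherwise require far more. This step is valid even if the subtree depends on the other arguments.

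\begin{remark}
The proof takes $N=k^38^k$ and defines $\gamma$ by $(1+\gamma)^{2N+1}=1+k^{-2N}/4$. We have not tried to optimize this value.
\end{remark}

\section{Two-Input Gates and Majority Gates}

For some gates, a tree of size two already yields a saving.

\begin{definition}
A \emph{majority circuit} is a circuit in which every gate either reads at most two nodes or computes the majority of three nodes, each possibly negated.
\end{definition}

\begin{theorem}\label{thm:explicit}
Consider a circuit with $k=2$ and $\varepsilon\geq0.14$, or a majority circuit with $\varepsilon\geq0.21$. Every set $S$ of nodes is sampled by a random set $T$ with $\E|T|\leq2|S|$. Consequently, a function that the circuit computes with advantage $\Delta$ depends on at most $2/\Delta^2$ variables.
\end{theorem}

The saving here comes from reading only some of the arguments of a gate. For instance, a majority equals the average of two of its arguments unless those two disagree, and that average can be estimated from one of them chosen at random.

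\section{Conclusion}

We have shown that the noise threshold of circuits lies strictly below the Evans--Schulman bound for every fan-in. Slightly below that bound, the mean output of any circuit can still be estimated from a bounded expected number of inputs.

Our bounds remain well above the known thresholds for formulas, and whether circuits tolerate more noise than formulas in this model is still open. A more modest question is whether $\gamma$ can be chosen independently of $k$. Our argument relies on rare events in large trees, so it is unlikely to answer either question without a further idea.

\appendix

\section{Probe Construction}

The proofs of Theorems~\ref{thm:sample} and~\ref{thm:explicit} dismantle the circuit through a random sequence of \emph{states}. A state has three parts.

\begin{enumerate}
\item A \emph{remaining circuit}. It contains all inputs and some of the original gates, in their original order. A remaining gate $v$ computes some function of a set of remaining nodes contained in $P(v)$. It is either \emph{noisy}, as before, or \emph{exact}, meaning that $\xi_v=1$.
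\item A finite list of \emph{probes}. A probe is a rooted tree. Its leaves are labeled by remaining nodes. Its internal vertices are gates that have been removed from the circuit, and each keeps its function and its own independent noise of mean $\theta$. A constant gate is an internal vertex with no children. No gate occurs twice as an internal vertex in the list, and every edge of a probe is an edge of the original circuit. The \emph{value} of a probe is the value of its root, computed from the values of its leaves.
\item A real function $\varphi$ of the values of the probes.
\end{enumerate}

The \emph{size} of a probe is its number of internal vertices. A probe of size zero is \emph{bare}. It consists of one leaf, and its root is the node labeling that leaf.

\begin{definition}
A \emph{move} replaces a state by a random state in such a way that, for each $x$, the expectation of $\E_x\varphi$ is unchanged and the expectation of $\E_x\varphi^2$ does not increase. The random choices in a move are independent of the noise, and their distribution does not depend on $x$. The distribution of the new circuit and probes does not depend on $\varphi$.
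\end{definition}

The initial state has the whole circuit, a bare probe at each node of $S$, and the given function $\varphi$. Suppose that a bounded sequence of moves, each selected without reference to $\varphi$, ends with only bare probes at inputs. Let $T$ be the set of these inputs, and let $F_A$ be the conditional expectation of the final function given $T=A$. By Jensen's inequality, $T$ samples $S$.

We now describe three moves that preserve both moments exactly.

\emph{Merging.} Two bare probes at the same node have the same value, so we may keep one of them.

\emph{Advancing.} Let $u$ be the last remaining gate, so that no remaining gate reads it. If $u$ labels no leaf, delete it. If $u$ is noisy and labels exactly one leaf, remove it from the circuit and turn that leaf into an internal vertex, whose children are leaves labeled by the nodes that $u$ reads. If $u$ is exact and its only leaf is a bare probe, delete $u$, replace this probe by bare probes at the nodes that $u$ reads, and substitute the function of $u$ into $\varphi$.

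\emph{Splitting.} Given its arguments, a noisy gate has the distribution of an exact gate with probability $\theta$, and of each constant sign with probability $(1-\theta)/2$. To \emph{split} a gate $u$ is to draw one of these three outcomes. We do this in two situations.
\begin{itemize}
\item The gate $u$ is the root of a probe of positive size. If it becomes exact, replace the probe by the subtrees at its children and substitute the function of $u$ into $\varphi$. If it becomes constant, substitute the constant into $\varphi$ and delete the probe.
\item The gate $u$ is a remaining noisy gate whose only leaf is a bare probe. If it becomes exact, keep the probe. If it becomes constant, substitute the constant into $\varphi$ and into every gate that reads $u$, and delete $u$ and the probe.
\end{itemize}

Finally, we may always lower the error rate. Suppose that $\theta\leq\theta_0\leq1$ and $\theta_0>0$. Write each $\xi_v$ as a product of independent signs with means $\theta_0$ and $\theta/\theta_0$. Draw the second sign at the outset and absorb it into $g_v$. This leaves the graph unchanged and takes majority circuits to majority circuits. It therefore suffices to prove Theorems~\ref{thm:sample} and~\ref{thm:explicit} at the largest value of $\theta$ that they allow.

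\section{Preliminary Results}

\subsection{Lemma 1}

A \emph{top} of a probe is a nonempty set of internal vertices that contains the parent of each of its members other than the root. Deleting a top leaves a list of subtrees, each of which is a probe.

\begin{lemma}\label{lem:replace}
Fix a probe with value $Y$ and a top of it. Let $Z$ be the vector of values of the subtrees below the top, and let $\mu(z)$ be the mean of $Y$ over the noise in the top when these subtrees have values $z$. Let $H$ be a random function with
\[
\E H(z)=\mu(z)\quad\text{and}\quad\E H(z)^2\leq1\qquad\text{for all }z .
\]
Then there is a move that draws $H$ and replaces the probe by the subtrees that $H$ reads.
\end{lemma}

\begin{proof}
Since $Y$ is a sign, we can write $\varphi=a+bY$, where $a$ and $b$ are functions of the values of the other probes. Take $a+bH(Z)$ as the new function. The noise in the top is independent of $(a,b,Z)$. Conditional on $(a,b,Z)$, both the old and the new function have mean $a+b\mu(Z)$. Their conditional second moments are
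\[
a^2+2ab\mu(Z)+b^2\quad\text{and}\quad a^2+2ab\mu(Z)+b^2\,\E[H(Z)^2\mid Z],
\]
and the second is at most the first.
\end{proof}

The main special case is \emph{opening}. Here the top is the root alone, with function $g$, so that $\mu=\theta g$. With probability $\eta$ the opening \emph{succeeds}: we take $H=g/\theta$ and keep all the subtrees. Otherwise we take $H=0$ and keep none. To \emph{collapse} a probe is to open it, then open each resulting probe of positive size, and so on. What is left is a random set of its leaves, as bare probes. We say that these leaves \emph{survive}.

\subsection{Lemma 2}

For the rest of Appendix B and in the proof of Theorem~\ref{thm:sample}, set
\[
N=k^38^k,\qquad \delta=\tfrac12k^{-2N},\qquad \lambda=1+\gamma=(1+\delta/2)^{1/(2N+1)},\qquad \eta=\lambda/k .
\]
Then $k\gamma\leq1$ and $1/k\leq\eta\leq9/16$. In particular, $\eta^{2N}\geq2\delta$ and $(1-\theta)/2\geq1/8$.

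We assign a \emph{charge} of $1/2$ to a bare probe at an input and a charge of $1$ to every other probe. We assign a further charge of $k$ to each remaining exact gate. The \emph{weight} of a node $v$ is $w(v)=\lambda^{d(v)}$, where $d$ is computed in the original circuit, and the weight of a probe is that of its root. We discard at the outset all gates with no path to $S$, so every weight that occurs is finite. The \emph{potential} $\Phi$ of a state is the sum of charge times weight over all probes and all remaining exact gates.

If $v$ reads $u$, then $w(u)\leq\lambda w(v)$. Hence every vertex of a probe $\tau$ of size at most $N$ has weight at most $\lambda^Nw(\tau)$. Suppose that a move replaces $\tau$ by probes and exact gates located at its vertices, with expected total charge at most $\lambda^{N+1}-\delta$. Their expected contribution to $\Phi$ is then at most
\begin{equation}\label{eq:saving}
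\lambda^N(\lambda^{N+1}-\delta)\,w(\tau)\leq(1-\delta/2)\,w(\tau).
\end{equation}

Call a probe of positive size \emph{deficient} if it has a leaf labeled by an input, or an internal vertex with fewer than $k$ children.

\begin{lemma}\label{lem:collapse}
Suppose that all probes have size at most $N$. Neither of the following moves increases $\Phi$ in expectation.
\begin{enumerate}
\item Collapse a deficient probe.
\item Given two leaves with the same label, collapse the probes of positive size that contain them, and merge the two leaves if both are then present.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider the collapse of a probe. A leaf at depth $j$ survives with probability $\eta^j$, and all leaves survive together with probability at least $\eta^N$. Let the internal vertex $v$ have depth $j_v$ and $k_v$ children. By telescoping over the tree, the expected number of surviving leaves is
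\begin{equation}\label{eq:leaves}
1+\sum_v\eta^{j_v}(k_v\eta-1)\leq1+\gamma N\leq\lambda^N .
\end{equation}

For the first move, suppose that some $k_v<k$. Its term in \eqref{eq:leaves} is at most $\eta^{j_v}(\gamma-\eta)\leq\gamma-\eta^N$. If instead some leaf is labeled by an input, that leaf survives with probability at least $\eta^N$ and has charge only $1/2$. In either case the expected charge is at most $\lambda^N-\eta^N/2$, and \eqref{eq:saving} applies.

For the second move, the claim is immediate if both leaves are bare probes. Suppose next that exactly one probe $\tau$ is collapsed, either because it contains both leaves or because the other leaf is a bare probe. With probability at least $\eta^N$ both leaves are present afterward. Merging then removes a leaf of $\tau$, whose charge is at least $1/2$. Again \eqref{eq:saving} applies.

Finally, suppose that two probes $\sigma$ and $\tau$ are collapsed, with $w(\sigma)\leq w(\tau)$. Both leaves survive with probability at least $\eta^{2N}$, and in that event we remove the one that came from $\tau$. The expected charge left by $\tau$ is at most $\lambda^N-\delta$, and that left by $\sigma$ is at most $\lambda^N$. Their expected contribution to $\Phi$ is at most
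\[
(1+\delta/2)\,w(\sigma)+(1-\delta/2)\,w(\tau)\leq w(\sigma)+w(\tau).\qedhere
\]
\end{proof}

\subsection{Lemma 3}

\begin{lemma}\label{lem:large}
Let $\tau$ be a probe of size $N$ that is not deficient. Suppose that each of its leaves is labeled by a noisy gate that labels no other leaf in the state. Then there is a move that does not increase $\Phi$ in expectation and that replaces $\tau$ by a possibly empty list of its disjoint proper subtrees. It leaves all other probes in place, and every remaining gate that it makes exact labels a bare probe.
\end{lemma}

\begin{proof}
The root has $k$ children. Let $\sigma$ be a largest subtree at a child of the root. It has size at least $(N-1)/k\geq1$. Every internal vertex has $k$ children, so the number $L$ of leaves of $\sigma$ satisfies
\[
L\geq(k-1)\frac{N-1}{k}+1\geq\frac Nk=k^28^k .
\]
Write the function at the root as $g(y,z)$. Here $y$ is the value of $\sigma$, and $z\in\{-1,1\}^{k-1}$ lists the values of the other subtrees, which we call the \emph{side probes}. By \eqref{eq:saving}, it suffices to produce expected charge at most $\lambda^{N+1}-\delta$.

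\emph{Case 1: $g(1,z)\neq g(-1,z)$ for all $z$.} Then $g(y,z)=y\,h(z)$ for a sign-valued function $h$. Apply Lemma~\ref{lem:replace} to the top that consists of the roots of $\tau$ and $\sigma$. Their two noise variables multiply, so $|\mu|=\theta^2=\eta$ everywhere. Take $H=\mu/\eta^2$ with probability $\eta^2$ and $H=0$ otherwise. There are $2k-1$ subtrees below the top, so the expected charge is at most
\[
(2k-1)\eta^2\leq\tfrac34\lambda^2\leq\lambda^{N+1}-\delta .
\]

\emph{Case 2: $g(1,z^*)=g(-1,z^*)$ for some $z^*$.} Open the root and, if this succeeds, collapse $\sigma$. By \eqref{eq:leaves}, the expected charge at this point is at most
\[
\eta(k+\gamma N)=\lambda(1+\gamma N/k)\leq\lambda^{N+1}.
\]
Let $\mathcal E$ be the event that the openings at the root and at all internal vertices of $\sigma$ succeed. It has probability at least $\eta^N$. Outside $\mathcal E$ we do nothing further.

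On $\mathcal E$, the probe $\tau$ has been replaced by the $k-1$ side probes and by $L$ bare probes from $\sigma$. We claim that, whatever the function was before the move, its restriction to $z=z^*$ now does not depend on these $L$ probes. After the root is opened, the function is $a+b\,g(y,z)/\theta$, where $a$ and $b$ depend only on the probes other than $\tau$. At $z=z^*$ this does not depend on $y$. Each later opening writes the function as $a'+b'y'$, where $y'$ is the value of a subtree of $\sigma$, and substitutes for $y'$. Inductively $b'$ vanishes at $z=z^*$, so the restriction to $z=z^*$ never changes. This proves the claim.

Now, on $\mathcal E$, split the root of each side probe independently. This is allowed because a bare side probe is at a noisy gate that labels no other leaf. After the split, each side probe accounts for a charge of at most $k+1$ in place of $1$. With probability
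\[
\Big(\frac{1-\theta}{2}\Big)^{k-1}\geq8^{1-k},
\]
all the side probes become constant, with values $z^*$. In that event the claim allows us to delete the $L$ bare probes, each of charge $1$. Conditional on $\mathcal E$, the expected change in charge is therefore at most
\[
k(k-1)-8^{1-k}L\leq k(k-1)-8k^2\leq-1 .
\]
The overall expected charge is at most $\lambda^{N+1}-\eta^N\leq\lambda^{N+1}-\delta$.
\end{proof}

\section{Omitted Proofs}

\subsection{Theorem \ref{thm:sample}}

\begin{proof}
By Appendix A we may assume that $\eta=\lambda/k$. Starting from the initial state, repeatedly carry out the first of the following steps that applies.
\begin{enumerate}
\item If two leaves have the same label, make the second move of Lemma~\ref{lem:collapse}.
\item If some probe is deficient, collapse it.
\item If some probe has size $N$, make the move of Lemma~\ref{lem:large}.
\item If a gate remains, advance.
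\item Stop.
\end{enumerate}

The algorithm maintains two properties. First, every probe has size at most $N$. Sizes grow only in step (4), by one at a time, and that step is reached only when all sizes are below $N$. Second, every remaining exact gate labels a bare probe. This holds when the gate is made exact. Steps (1) to (3) remove an existing bare probe only by merging it with a copy, and step (4) removes it only together with its gate.

These properties show that the steps are well defined. In steps (3) and (4), each node labels at most one leaf, so the only leaf of an exact gate is its bare probe. Thus one of the three forms of advancing applies in step (4). In step (3) the probe is not deficient, so its leaves are labeled by noisy gates, as Lemma~\ref{lem:large} requires.

Consider the number of remaining gates, the total size of the probes, and the number of probes. Each of steps (1) to (4) decreases this triple in the lexicographic order, and each has finitely many outcomes. Hence the algorithm stops after a bounded number of steps.

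No step increases $\Phi$ in expectation. For steps (1) to (3), this is the content of Lemmas~\ref{lem:collapse} and~\ref{lem:large}. Advancing past a noisy gate leaves $\Phi$ unchanged. Advancing past an exact gate $u$ removes $(k+1)w(u)$ and adds at most $k\lambda w(u)\leq(k+1)w(u)$.

When the algorithm stops, no gate remains. A probe of positive size would then have a leaf labeled by an input or an internal vertex without children, and so it would be deficient. Thus all probes are bare and are at distinct inputs. The set $T$ of these inputs samples $S$. The initial potential is at most $|S|$, and so
\[
\E\sum_{i\in T}\tfrac12\lambda^{d(i)}\leq|S| .\qedhere
\]
\end{proof}

\subsection{Theorem \ref{thm:threshold}}

\begin{proof}
Let $T$ sample $S$, let $|\varphi|\leq1$, and let $x$ and $x'$ differ only in coordinate $i$. We have $F_T(x_T)=F_T(x'_T)$ unless $i\in T$. By the Cauchy--Schwarz inequality,
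\begin{equation}\label{eq:influence}
|\E_x\varphi(Y_S)-\E_{x'}\varphi(Y_S)|
=\big|\E\big[\mathbf 1\{i\in T\}\big(F_T(x_T)-F_T(x'_T)\big)\big]\big|
\leq2\sqrt{\Pr(i\in T)} .
\end{equation}
Theorem~\ref{thm:sample} gives $\Pr(i\in T)\leq2|S|(1+\gamma)^{-d(i)}$. The total variation distance is half the supremum over $\varphi$ of the left side of \eqref{eq:influence}. This proves the second part.

For the first part, take $S=\{o\}$ and $\varphi=Y_o$. If $f$ depends on coordinate $i$, choose $x$ and $x'$ as above with $f(x)\neq f(x')$. The left side of \eqref{eq:influence} is then at least $2\Delta$, so $\Pr(i\in T)\geq\Delta^2$. Since $\E|T|\leq2$, there are at most $2/\Delta^2$ such coordinates. No single $\Delta>0$ can therefore serve all functions when $k\eta\leq1+\gamma$, which gives the bound on $\varepsilon_k$.
\end{proof}

\subsection{Theorem \ref{thm:explicit}}

\begin{proof}
We may assume that $\theta=0.72$ for two-input gates, and that $\theta=0.58$ and $k=3$ for majority circuits. Then $\eta=0.5184$ and $\eta=0.3364$, respectively. We use no splitting, and between steps all probes have size at most one. We show that the number of probes does not increase in expectation until no gate remains.

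If two leaves have the same label, they lie in different probes. Collapse whichever of these has size one, and merge the two leaves if both are then present. In place of two probes, the expected number is at most $2k\eta-\eta^2$ if both had size one, at most $1+(k-1)\eta$ if one had size one, and $1$ if both were bare. All of these are below $2$ in both cases.

Otherwise, let $u$ be the last gate. If it labels no leaf or labels a bare probe, advance. The remaining possibility is that $u$ labels a leaf of a probe of size one. Except in one easy case noted below, we then advance and apply Lemma~\ref{lem:replace} to the top formed by the two internal vertices of that probe. It suffices to find an $H$ that reads at most one leaf in expectation. Let $G$ be the value of $g_u$ on the arguments of $u$. Write the function at the root as $g(y,z)$, where $y=\xi_uG$.

\emph{Two-input gates.} If $g$ does not depend on $y$, take $H=\mu/\eta$ with probability $\eta$ and $H=0$ otherwise. This reads at most $\eta$ leaves in expectation. If $g=\pm y$ or $g=\pm yz$, take $H=\mu/\eta^2$ with probability $\eta^2$ and $H=0$ otherwise. This reads at most $3\eta^2<1$ leaves in expectation.

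Every other $g$ is a conjunction, up to negation of its arguments and its output. We may thus assume that $g(y,-1)=-1$ and $g(y,1)=y$. Then $\mu=-\theta$ when $z=-1$, and $\mu=\eta G$ when $z=1$. Draw $H$ according to Table~\ref{tab:and}.

\begin{table}[h!]
\centering
\begin{tabular}{cccc}
\toprule
Probability & Leaves read & $H$ when $z=-1$ & $H$ when $z=1$\\
\midrule
$0.58$ & $0$ & $-0.14$ & $-0.14$\\
$0.13$ & $1$ & $-0.6388/0.42$ & $0.0812/0.13$\\
$0.29$ & at most $3$ & $-0.6388/0.42$ & $\eta G/0.29$\\
\bottomrule
\end{tabular}
\medskip
\caption{The estimate for a conjunction.}
\label{tab:and}
\end{table}

Since $0.58\cdot0.14=0.0812$, we have $\E H=\mu$. The second moments at $z=-1$ and at $z=1$ are
\[
0.011368+\frac{0.6388^2}{0.42}<0.99\quad\text{and}\quad 0.011368+\frac{0.0812^2}{0.13}+\frac{\eta^2}{0.29}<0.99 .
\]
The expected number of leaves read is at most $0.13+3\cdot0.29=1$.

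\emph{Majority circuits.} If the root has at most two children, we open it instead of advancing. This leaves at most $2\eta<1$ probes in expectation. Otherwise, after absorbing negations into $G$, $z_1$, and $z_2$, we have
\[
\mu=0.29\,(z_1+z_2)+\eta\,G\,\mathbf 1\{z_1\neq z_2\}.
\]
Draw $H$ according to Table~\ref{tab:maj}.

\begin{table}[h!]
\centering
\begin{tabular}{ccc}
\toprule
Probability & Leaves read & $H$\\
\midrule
$0.625$ & $0$ & $0$\\
$0.085$ & $1$ & $z_1$\\
$0.085$ & $1$ & $z_2$\\
$0.065$ & $2$ & $z_1+z_2$\\
$0.14$ & at most $5$ & $z_1+z_2+(\eta/0.14)\,G\,\mathbf 1\{z_1\neq z_2\}$\\
\bottomrule
\end{tabular}
\medskip
\caption{The estimate for a majority.}
\label{tab:maj}
\end{table}

Again $\E H=\mu$. The second moment is $0.17+4\cdot0.205=0.99$ when $z_1=z_2$, and it is $0.17+\eta^2/0.14<0.98$ otherwise. The expected number of leaves read is at most $0.17+0.13+0.70=1$.

The procedure terminates by the lexicographic argument used for Theorem~\ref{thm:sample}. Once no gate remains, the expected number of probes is at most $|S|$. Collapse those of size one, each of which leaves at most $k\eta<2$ bare probes in expectation. The resulting set $T$ of inputs samples $S$ and satisfies $\E|T|\leq2|S|$. The bound on the number of variables follows from \eqref{eq:influence} as before.
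\end{proof}

\end{document}
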